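\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\mathcal{C}}

\begin{document}

\title{Almost every billiard code determines its polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every polygon, rational or not, the sequence of sides hit by almost every billiard orbit determines the polygon up to similarity, or up to affine similarity if the polygon is right-angled. The absence of generalized diagonals is not enough: we construct non-similar rational heptagons sharing the code of a dense orbit in a non-exceptional direction. They show that code equivalence does not imply order equivalence, which answers a question of Bobok and Troubetzkoy.
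\end{abstract}

\maketitle

\section{Introduction}

Follow one billiard orbit in a polygon $P$ and write down the sides it hits. {\em Does this single sequence determine $P$?} Bobok and Troubetzkoy \cite{BT2} call two polygons code equivalent if they carry orbits with the same sequence whose foot points are dense in the two boundaries. They proved that if $P$ is rational and its orbit has a uniquely ergodic, non-exceptional direction, then the polygons are similar, or right-angled and affinely similar.

We first remove the rationality of $P$ and the density of the second orbit. For every polygon $P$, the code of almost every orbit occurs in no other polygon with the same number of sides, apart from the similar and affinely similar ones (Theorem \ref{main}). For irrational $P$ it suffices that the orbit closure has positive measure, and then neither the number of sides of the second polygon nor their order has to be known (Theorem \ref{irr}).

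We then ask whether the regularity of the orbit can be dropped. It cannot. Without any regularity even the angles are not determined (Example \ref{hex}). A more delicate case is that of a non-exceptional orbit in a rational polygon which is not right-angled. Here we show that the stronger relation of order equivalence always forces similarity (Theorem \ref{order}), whereas code equivalence does not (Theorem \ref{hept}). This gives a negative answer to the question, raised in \cite{BT2}, whether code equivalence implies order equivalence for non-exceptional orbits. We do not know whether an irrational polygon is determined by {\em every} non-exceptional orbit with dense foot points.

Order equivalence was introduced in \cite{BT1}, and \cite{BT3} treats the periodic codes of rational polygons. For arbitrary polygons the closest result is the Bounce Theorem of Duchin, Erlandsson, Leininger and Sadanand \cite{DELS}: the set of {\em all} codes determines the polygon, with the same right-angled exception. Calderon, Coles, Davis, Lanier and Oliveira \cite{CCDLO} recover the order of the sides from this set and show that finitely many finite words cannot determine the shape. Theorem \ref{main} replaces the set of all codes by one typical code. Our analytic tool comes from the recent proof by OpenAI \cite{OA} that irrational triangular billiards are ergodic, which builds on work of Forni and Moll \cite{FM}. We extend that argument to polygons and to vector valued functions, and apply it to the direction of the second orbit.

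\section{Polygonal Billiards}

Polygons are compact and simply connected, and have no angle $\pi$ or $2\pi$. We number the corners $p_1,\dots,p_k$ of $P$ counterclockwise and put $e_i=[p_i,p_{i+1}]$. Directions are unit vectors $\theta\in S^1\subset\C$, and $\wedge$ denotes the determinant. Let $r_i$ be the linear reflection fixing the direction of $e_i$, and let $D$ be the group generated by the $r_i$. The polygon is {\em rational} if $D$ is finite, and then we write $\#D=2N$. The case $N=2$ is that of right-angled polygons. Two right-angled polygons are {\em affinely similar} if, up to isometry, one is obtained from the other by scaling the two side directions.

The billiard flow acts on $P\times S^1$ and preserves Lebesgue measure. The billiard map $T$ acts on the set $V_P$ of inward vectors based on the sides. For $u\in V_P$ with infinite forward orbit, the {\em code} $\sigma^+(u)$ lists the indices of the sides hit. A {\em chord} is the piece of a trajectory between two successive collisions. Its {\em future} is the sequence of sides hit from its end on, and its {\em past} is defined in the same way in reversed time. The number of collisions per unit length is bounded, so a trajectory with $m$ collisions has length at least $cm-C$.

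A generalized diagonal is a trajectory from a corner to a corner; the sides are counted among them. We call $\theta$, and any vector of direction $\theta$, {\em non-exceptional} if no generalized diagonal has its direction in $D\theta$. This excludes only countably many directions, among them those of all periodic orbits.

\begin{theorem}\cite{GKT}\label{gkt}
A point with a periodic code is periodic. A non-periodic sequence is the code of at most one point.
\end{theorem}

In particular, no code in a non-exceptional direction is eventually periodic.

Let $P$ be rational and $u$ non-exceptional, of direction $\theta$. The sets $e_i\times\{\theta'\}$ with $\theta'\in D\theta$ inward are called {\em edges}, and their union is the {\em skeleton} $K_P$. On it $T$ is a minimal interval exchange for the {\em phase length} $|\theta'\wedge dx|$, see \cite{MT}. The point $u$ is {\em generic} if moreover its orbit is bi-infinite and this exchange is uniquely ergodic. Almost every point is generic \cite{KMS}.

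\begin{definition}
Suppose that the forward orbits of $u\in V_P$ and $v\in V_Q$ have foot points $x_n$ and $y_n$ dense in $\partial P$ and $\partial Q$. The polygons are {\em code equivalent} with leaders $u,v$ if they have the same number of sides and $\sigma^+(u)=\sigma^+(v)$. They are {\em order equivalent} with leaders $u,v$ if $x_n\mapsto y_n$ preserves the cyclic order.
\end{definition}

\begin{theorem}\cite[Sections 5--8]{BT2}\label{bt}
Let $P$ be rational and $u$ non-exceptional.
\begin{itemize}
\item[(i)] Let $P,Q$ be code equivalent with leaders $u,v$. Then $Q$ is rational, $v$ is non-exceptional, and the correspondence between the two orbits extends to a conjugacy $\Phi\colon K_P\to K_Q$ which maps edges homeomorphically onto edges. If $\Phi$ preserves phase length, which up to scaling is the case when $u$ is generic, then $Q$ is similar to $P$ if $N\ge3$ and affinely similar to $P$ if $N=2$.
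\item[(ii)] Let $P,Q$ be order equivalent with leaders $u,v$. Then they are code equivalent with these leaders, and $x_n\mapsto y_n$ extends to a homeomorphism $\phi\colon\partial P\to\partial Q$ taking sides to sides.
\end{itemize}
\end{theorem}

\section{Coding by sides}\label{coding}

We begin with a version of Theorem \ref{gkt} for limits of codes.

\begin{lemma}\label{unique}
Consider two sequences of chords in a polygon $Q$ whose oriented lines converge to $L$ and $L'$. If their futures converge to the same non-periodic sequence $\sigma$, then $L=L'$. The same holds for pasts.
\end{lemma}

\begin{proof}
Unfold $Q$ along $\sigma$. The $m$-th unfolded side is at distance at least $cm-C$ from the first. Hence two trajectories with $m$ common symbols have directions differing by $O(1/m)$, and $L,L'$ have the same direction.

Suppose that $L\ne L'$, and let $L''$ be a parallel line strictly between them. Fix $m$. Far enough along the two sequences, the two unfolded trajectories stay on opposite sides of $L''$ for $m$ collisions. In each copy of $Q$ their chords and pieces of two sides bound a quadrilateral. It lies in that copy, since $Q$ is simply connected, and $L''$ crosses it from one of these sides to the other. As $m$ is arbitrary, every such $L''$ is a trajectory with code $\sigma$. This contradicts Theorem \ref{gkt}.
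\end{proof}

For the rest of this section let $u\in V_P$ and $v\in V_Q$ have infinite forward orbits with the same code, for some labelling of the sides. We write $f_i$ for the side of $Q$ which is hit when $u$ hits $e_i$. Let $c_n$ be the $n$-th chord of $u$, let $\theta_n$ be its direction, and let $L_n$ be the oriented line containing the $n$-th chord of $v$. Denote by $\Gamma$ the compact set of all limit points, as $n\to\infty$, of triples $(x,\theta_n,L_n)$ with $x\in c_n$. Its projection to $P\times S^1$ is the $\omega$-limit set $\omega(u)$ for the flow. Put
$$\Gamma(x,\theta)=\{L\colon (x,\theta,L)\in\Gamma\}.$$

\begin{lemma}\label{fibre}
Let $\theta$ be non-exceptional and $x\in P$. Then $\Gamma(x,\theta)$ has at most two elements. If $P\times\{\theta\}\subset\omega(u)$, it has exactly one.
\end{lemma}

\begin{proof}
Suppose that $x$ is not a corner. At least one of the two half-trajectories through $(x,\theta)$ is infinite. The futures, or the pasts, of chords approaching $(x,\theta)$ converge to its code. So $\Gamma(x,\theta)$ has at most one element by Lemma \ref{unique}.

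Suppose that $x$ is a corner and neither of the rays from $x$ in the directions $\pm\theta$ points into $P$. A trajectory close to $(x,\theta)$ makes a finite sequence of reflections near $x$ which depends only on $\theta$. It then follows a half-trajectory issuing from $x$, and this one is infinite. Again the futures converge, and there is at most one line.

In the remaining case fix a point $x^{\pm}$ close to $x$ on each of the rays which points into $P$. Chords approaching $(x,\theta)$ accumulate on $x^+$ or on $x^-$, so $\Gamma(x,\theta)$ is contained in the union of the sets $\Gamma(x^\pm,\theta)$. This proves the first claim. If both rays point into $P$, there are segments of direction $\theta$ in the interior of $P$ with endpoints arbitrarily close to $x^-$ and $x^+$. The set $\Gamma(\cdot,\theta)$ is constant along each of them, and it is non-empty when $P\times\{\theta\}\subset\omega(u)$. Since $\Gamma$ is compact, the sets $\Gamma(x^\pm,\theta)$ then coincide.
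\end{proof}

Let $\Theta$ be a $D$-invariant set of non-exceptional directions such that $P\times\Theta\subset\omega(u)$, and write $\Gamma(x,\theta)=\{\Lambda(x,\theta)\}$. The map $\Lambda$ is continuous on $P\times\Theta$ because $\Gamma$ is compact. Passing to the limit along the two orbits gives the following properties.
\begin{itemize}
\item[(L1)] $\Lambda(\cdot,\theta)$ is constant on chords of direction $\theta$.
\item[(L2)] For $x\in e_i$ the line $\Lambda(x,\theta)$ meets $f_i$, and $\Lambda(x,r_i\theta)$ is its mirror image in the line of $f_i$.
\item[(L3)] If $x\in e_i$ and $\theta$ is inward for $e_i$, then the direction of $\Lambda(x,\theta)$ lies in the closed half circle of inward directions of $f_i$.
\end{itemize}
Lemma \ref{unique}, with one of the two sequences constant, also gives
\begin{itemize}
\item[(L4)] if $\theta_n\in\Theta$ and $x\in c_n$, then $\Lambda(x,\theta_n)=L_n$.
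\end{itemize}

\section{Irrational Polygons -- Preparatory Results}

For triangles and scalar invariant functions the next theorem is due to OpenAI \cite{OA}. Our proof follows their method, which combines the Cauchy--Riemann identities of \cite{FM} with smoothing along long segments that avoid the corners. We use an anisotropic cutoff in place of their time averages, so that only one limit is needed.

\begin{theorem}\label{parallel}
Let $P$ be a polygon, let $U_1,\dots,U_k$ be unitary involutions of $\C^d$, and let $g\colon P\times S^1\to\C^d$ be bounded and measurable. Suppose that along almost every trajectory $g$ is constant on each chord and is multiplied by $U_i$ at each reflection in $e_i$. Then $g(x,\theta)=G(\theta)$ almost everywhere, for a function $G$ satisfying $G(r_i\theta)=U_iG(\theta)$.
\end{theorem}

\begin{proof}
Let $M$ be the double of $P$ with the corners removed. It is an oriented flat surface. Gluing the trivial bundles over the two copies of $P$ by $U_i$ along $e_i$ gives a flat Hermitian bundle. We regard $g$ as a section of its pullback to the unit tangent bundle $SM$. In an oriented flat coordinate $z$ put
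$$A=\theta\,\partial_z,\quad B=\bar\theta\,\partial_{\bar z},\quad X=A+B,\quad Y=i(A-B).$$
These operators are globally defined and commute. The fields $X$ and $Y$ are the derivatives along $\theta$ and perpendicular to $\theta$. The hypothesis says that $Xg=0$ in the sense of distributions. It suffices to prove that $Yg=0$, for then $g$ is independent of the position in every flat chart, including those which straddle a side.

{\em An energy inequality.} Write $a_j$ for the $j$-th Fourier component of a section $a$ in the variable $\theta$. Then $A$ raises the index by one and $B$ lowers it by one. Let $a,b$ vanish near the corners and belong to $L^2$ together with their $X$- and $Y$-derivatives. Since $A^*=-B$, integration by parts gives
$$E_j:=\langle Aa_j,Ab_j\rangle=\langle Ba_j,Bb_j\rangle .$$
From $(Xa)_j=Aa_{j-1}+Ba_{j+1}$ and $-i(Ya)_j=Aa_{j-1}-Ba_{j+1}$ we get
$$2(E_{j-1}-E_{j+1})=\langle (Xa)_j,-i(Yb)_j\rangle+\langle -i(Ya)_j,(Xb)_j\rangle .$$
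Sum over $j=m+1,m+3,\dots$ and use $E_j\to0$. With $|\cdot|_x$ the $L^2$ norm on the circle over $x$, we obtain
\begin{equation}\label{energy}
|\langle Aa_m,Ab_m\rangle|\le\int_M\big(|Xa|_x|Yb|_x+|Ya|_x|Xb|_x\big)\,dx .
\end{equation}

{\em Smoothing.} Let $\rho$ be the distance to the corners. Over $\{\rho>2\eps\}$ let $J_\eps$ be convolution in the position variable with a smooth radial probability kernel of radius $\eps$, the direction being transported parallel. Extend the result by zero. Where $\rho>2\eps$, the operator $J_\eps$ commutes with $X$, $Y$ and the Fourier projections, and $|YJ_\eps g|\le C/\eps$. Parallel translations preserve the measure, so $J_\eps$ and $\eps YJ_\eps$ are uniformly bounded on $L^2$. By the density of smooth compactly supported sections, $J_\eps$ tends strongly to the identity and
$$\kappa:=\eps\,\|YJ_\eps g\|_{L^2(\rho>2\eps)}\longrightarrow0\qquad(\eps\to0).$$

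Fix a smooth $\psi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, and put $a=\psi(\rho/\eps)J_\eps g$. Then $|Xa|,|Ya|\le C/\eps$, and $Xa$ is supported over $\{\rho\le3\eps\}$, a set of area $O(\eps^2)$. By (\ref{energy}), $\|Aa_m\|\le C$. Since $a\to g$ in $L^2$, it follows that $Ag_m\in L^2$.

{\em A long cutoff.} Put $\delta=\kappa+\eps$ and $\tau=\delta/\eps\ge1$. For $\zeta\in SM$ let $\rho_*(\zeta)$ be the infimum of $\max(|s|/\tau,|t|/\eps)$ over all straight segments from the foot point of $\zeta$ to a corner, where $s$ and $t$ are the components of the segment along $\zeta$ and perpendicular to $\zeta$. In other words, $\rho_*$ is the size of the largest immersed rectangle of proportions $\tau:\eps$ centred at $\zeta$. Therefore $|X\rho_*|\le1/\tau$ and $|Y\rho_*|\le1/\eps$. Polar coordinates along the rays issuing from the corners show that $\{\rho_*\le4\}$ has measure at most $C\tau\eps=C\delta$.

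Put $b=\psi(\rho_*-1)J_\eps g$. This section vanishes over $\{\rho\le3\eps\}$, it tends to $g$ in $L^2$, and
$$\|Xb\|\le C\sqrt\delta/\tau=C\eps/\sqrt\delta,\qquad \|Yb\|\le(\kappa+C\sqrt\delta)/\eps\le C\sqrt\delta/\eps .$$
By (\ref{energy}), $\|Ab_m\|\le C$. Hence $Ab_m\to Ag_m$ weakly in $L^2$.

Over $\{\rho>3\eps\}$ we have $Xa=0$, $Ya=YJ_\eps g$ and $Aa_m=J_\eps Ag_m$. Thus (\ref{energy}) for the pair $a,b$ gives
$$|\langle J_\eps Ag_m,Ab_m\rangle|\le\frac{\kappa}{\eps}\cdot\frac{C\eps}{\sqrt\delta}\le C\sqrt\kappa\longrightarrow0 .$$
The left side tends to $\|Ag_m\|^2$. So $Ag_m=0$ for all $m$, and $Yg=i(2A-X)g=0$.
\end{proof}

\begin{corollary}\label{ergodic}
The billiard flow in an irrational polygon is ergodic. Hence $\omega(u)=P\times S^1$ for almost every $u$, and for every $u$ whose orbit closure has positive measure.
\end{corollary}

\begin{proof}
Take $d=1$ and $U_i=1$. Then $G$ is invariant under an irrational rotation, so it is constant. The set $\omega(u)$ is closed and invariant, and it differs from the orbit closure by a null set.
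\end{proof}

\section{Irrational versus Arbitrary}

\begin{theorem}\label{irr}
Let $P$ be an irrational $k$-gon, and let the forward orbit of $u\in V_P$ have a closure of positive measure. Let $Q$ be any polygon and let $f_1,\dots,f_k$ be distinct sides of $Q$, in any order. Suppose that some $v\in V_Q$ has the same code with respect to the $f_i$ as $u$ has with respect to the $e_i$. Then a similarity maps $P$ onto $Q$ and each $e_i$ onto $f_i$.
\end{theorem}

\begin{proof}
By Corollary \ref{ergodic}, Section \ref{coding} applies with $\Theta$ the set of all non-exceptional directions.

{\em Step 1: the directions agree.} Let $g(x,\theta)\in S^1\subset\R^2$ be the direction of $\Lambda(x,\theta)$, and let $U_i$ be the linear reflection fixing the direction of $f_i$. By (L1), (L2) and Theorem \ref{parallel}, $g(x,\theta)=G(\theta)$ almost everywhere. Some $r_ir_{i+1}$ is an irrational rotation, and $U_iU_{i+1}$ is a rotation. Thus $G$, regarded as a function into $S^1\subset\C$, is an eigenfunction of an irrational rotation. So $G(\theta)=c\,\theta^m$ with $|c|=1$ and $m\in\Z$. By continuity $g(x,\theta)=c\,\theta^m$ on all of $P\times\Theta$.

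The line $L_n$ has direction $c\,\theta_n^m$, even if $\theta_n$ is exceptional. Indeed, let $x$ be an interior point of $c_n$. If $\theta\in\Theta$ is close to $\theta_n$, the trajectory through $(x,\theta)$ shares many symbols with the future of $c_n$, so the directions of $\Lambda(x,\theta)$ and $L_n$ are close.

By (L3), $|m|\le1$. If $m=0$, then $U_ic=c$, so the chords of $v$ would be parallel to the sides they hit. Therefore $m=\pm1$. After applying an isometry to $Q$ we may assume that $\Lambda(x,\theta)$ has direction $\theta$ and $L_n$ has direction $\theta_n$. By (L3), $f_i$ has the same inward normal as $e_i$. In particular $Q$ is irrational.

{\em Step 2: the second orbit is dense.} From now on we use only directions $\theta$ which are non-exceptional for both polygons. Define continuous maps
$$\phi_{i,\theta}\colon e_i\to f_i,\qquad \phi_{i,\theta}(x)=\Lambda(x,\theta)\cap f_i .$$
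Let $\Gamma'$ be defined like $\Gamma$ with the roles of $u$ and $v$ exchanged. If $x$ is interior to $e_i$ and $\phi_{i,\theta}(x)=y$, then the line through $x$ of direction $\theta$ belongs to $\Gamma'(y,\theta)$. By Lemma \ref{fibre}, $\phi_{i,\theta}$ is not constant. So $\omega(v)$ contains a non-degenerate interval of $f_i\times\{\theta\}$ for all but countably many $\theta$. By Fubini's theorem and invariance it has positive measure, and Corollary \ref{ergodic} gives $\omega(v)=Q\times S^1$.

Now Lemma \ref{fibre} shows that $\phi_{i,\theta}$ is injective on the open side, hence strictly monotone. It is also onto. Indeed, approximate $(y,\theta)$, with $y\in f_i$, by collisions of $v$. The corresponding collisions of $u$ accumulate at some $(x,\theta)$ with $x\in e_i$, and then $\phi_{i,\theta}(x)=y$.

{\em Step 3: the corners correspond.} Put $F_\theta(x)=\theta\wedge y$, where $y$ is any point of $\Lambda(x,\theta)$. From an interior point of $P$, at least one of the two rays of direction $\pm\theta$ first meets the boundary outside the corners. Hence $F_\theta$ is locally a strictly monotone function of $\theta\wedge x$. Since $P$ is connected, it is either increasing everywhere or decreasing everywhere.

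Write $f_i=[a_i,b_i]$, oriented counterclockwise, so that $b_i-a_i$ is a positive multiple of $p_{i+1}-p_i$. If $F_\theta$ is decreasing, then $\Lambda(p_i,\theta)$ contains both $b_i$ and $a_{i-1}$. If this happened for two non-parallel directions, we would have $b_i=a_{i-1}$ for all $i$. The counterclockwise boundary of $Q$ would then be $f_k,\dots,f_1$, with total turning $-2\pi$, which is impossible. After discarding at most two directions, all $F_\theta$ are therefore increasing, and $\Lambda(p_i,\theta)$ contains $b_{i-1}$ and $a_i$. So $b_{i-1}=a_i=:q_i$. The $q_i$ are all the corners of $Q$, and $F_\theta(p_i)=\theta\wedge q_i$.

Let $[p_i,p_j]$ be a side or a diagonal of $P$. By the monotonicity of $F_\theta$, the numbers $\theta\wedge(q_j-q_i)$ and $\theta\wedge(p_j-p_i)$ have the same sign for a dense set of $\theta$. Thus $q_j-q_i=\lambda_{ij}(p_j-p_i)$ with $\lambda_{ij}>0$. Triangulate $P$ by diagonals. The three factors in each triangle are equal, so all the factors are equal. Hence $Q$ is homothetic to $P$.
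\end{proof}

\section{Rational versus Arbitrary -- Main Result}

For rational $P$ it remains to show that the density of the second orbit is automatic.

\begin{proposition}\label{dense}
Let $P,Q$ be $k$-gons, with $P$ rational. If $u\in V_P$ is non-exceptional and $\sigma^+(u)=\sigma^+(v)$ for some $v\in V_Q$, then $P,Q$ are code equivalent with leaders $u,v$.
\end{proposition}

\begin{proof}
By minimality, Section \ref{coding} applies with $\Theta$ the $D$-orbit of the direction of $u$. Here $f_i=[q_i,q_{i+1}]$ are the sides of $Q$ in counterclockwise order.

We claim that the direction of $\Lambda$ is constant on each edge of $K_P$. The points which reach a corner within $n$ steps cut the edge into $O(n)$ intervals. Their lengths tend to $0$ uniformly, and $T^n$ is an isometry on each of them. Take two points of one interval and unfold $Q$ along their common word. By (L1), (L2) and the uniform continuity of $\Lambda$ on $K_P$, the two lines are $o(1)$-close both in the first copy of $Q$ and in the $n$-th copy. These copies are at distance at least $cn-C$, because the word occurs in the code of $v$. So the direction varies by $o(1/n)$ on each interval. Summing over the intervals proves the claim.

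By (L1) and continuity, the direction of $\Lambda(x,\theta)$ is a function $\vartheta(\theta)$ of $\theta$ alone. The orbit of $u$ visits every edge, so by (L4) $\vartheta(\theta)$ is strictly inward for $f_i$ whenever $\theta$ is inward for $e_i$.

Next we show that $q_i\in\Lambda(p_i,\theta)$ for every $\theta\in\Theta$. Suppose first that $\theta$ is inward for both $e_{i-1}$ and $e_i$. Then $y\mapsto\vartheta(\theta)\wedge y$ is strictly monotone along $f_{i-1}\cup f_i$. The line $\Lambda(p_i,\theta)$ meets both these sides, so it passes through $q_i$. Such directions $\theta$ fill an arc between two mirrors of the dihedral group generated by $r_{i-1}$ and $r_i$, and this arc meets the orbit of every element of $\Theta$ under that group. The general case now follows from (L2).

Thus on every edge the continuous map $x\mapsto\Lambda(x,\theta)\cap f_i$ takes the endpoints of $e_i$ to those of $f_i$. It is therefore onto $f_i$, and each of its values is a limit of foot points of $v$.
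\end{proof}

\begin{theorem}\label{main}
Let $P$ be any $k$-gon. For almost every $u\in V_P$ the following holds. If $Q$ is a $k$-gon and $\sigma^+(v)=\sigma^+(u)$ for some $v\in V_Q$, then $Q$ is similar to $P$, or $P$ is right-angled and $Q$ is affinely similar to $P$.
\end{theorem}

\begin{proof}
If $P$ is irrational, apply Corollary \ref{ergodic} and Theorem \ref{irr}. If $P$ is rational, almost every $u$ is generic, and Proposition \ref{dense} and Theorem \ref{bt}(i) apply.
\end{proof}

In particular, the conclusion of the Bounce Theorem of \cite{DELS} holds as soon as every code of $P$ is a code of $Q$.

\section{Code versus order equivalence}

We now turn to leaders which are not generic. Exceptional leaders do not even determine the angles.

\begin{example}\label{hex}
Fix an irrational $a\in(0,1)$ and a number $s\ge0$ with $s^2\ne a(1-a)$. Consider the triangle with vertices $(0,0)$, $(a,s)$, $(1,0)$, which is degenerate for $s=0$. On each of its two upper sides erect a right triangle having that side as hypotenuse and its apex vertically above the midpoint. Do the same below the base. The union is a hexagon $H_s$, convex for large $s$.

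A vertical ray entering one of the right angles is reflected twice and leaves vertically, its abscissa reflected in that of the apex. So the roof acts by $x\mapsto a-x \pmod 1$ and the floor by $x\mapsto1-x$. Their composition is an irrational rotation. The code of a vertical orbit and the abscissas of its foot points do not depend on $s$. Hence all the $H_s$ are code equivalent and order equivalent. But the angle at $(0,0)$ is $\frac\pi2+\frac12\arctan\frac sa$. In particular $H_0$ is rational, while $H_s$ is irrational for all but countably many $s$.
\end{example}

The next result was proved for generic leaders in \cite{BT1}.

\begin{theorem}\label{order}
Let $P$ be rational with $N\ge3$. If $P,Q$ are order equivalent with leaders $u,v$ and $u$ is non-exceptional, then $Q$ is similar to $P$.
\end{theorem}

\begin{proof}
Let $\Phi$ and $\phi$ be as in Theorem \ref{bt}. Let $\mu$ be the phase length of $K_P$, and let $\nu$ be the pullback under $\Phi$ of the phase length of $K_Q$. Both measures are $T$-invariant. On each edge, $\mu$ is a constant multiple of arc length and $\nu$ is a constant multiple of its pullback under $\phi$. Since $N\ge3$, there are two edges $E,E'$ over the same side such that the switch $E\to E'$ fixing the foot points multiplies $\mu$ by some $\lambda>1$. It multiplies $\nu$ by a constant $\lambda'$.

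By minimality there is an $\ell$ such that every orbit segment of $\ell$ steps meets $E$. The two finite sets of interior points of edges which reach a corner within $\ell$ steps forward, respectively backward, are disjoint. So there is a $\delta>0$ such that every open interval $I$ with $\mu(I)<\delta$ avoids one of them. Some positive or negative power of $T$ then carries $I$ in one piece into $E$, where we apply the switch. Repeat this until the $\mu$-length first reaches $\delta$, say $n$ times. The final interval has $\mu$-length and $\nu$-length bounded above and below by positive constants. Hence
$$\mu(I)\asymp\lambda^{-n},\qquad \nu(I)\asymp(\lambda')^{-n}\asymp\mu(I)^\kappa,\qquad \kappa=\log\lambda'/\log\lambda .$$
Cutting an edge into many equal parts shows that $\kappa=1$. So $\lambda'=\lambda$, and the distribution function of $\nu$ with respect to $\mu$ is Lipschitz on each edge.

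Let $I$ shrink to a point where this function is differentiable. On $I$ it differs from an affine function by $o(\mu(I))$. On the expanded interval, whose length is at least $\delta$, it therefore differs from an affine function by $o(1)$. Passing to a limit, we find an interval on which $\nu$ is a constant multiple of $\mu$. By minimality and invariance the same holds on all of $K_P$. After scaling $Q$, Theorem \ref{bt}(i) applies.
\end{proof}

The corresponding statement for code equivalence is false. Let $\cone$ be the open cone of vectors $\xi=(a,b,t,w,c)$ with $0<t<b$, $w>0$, $t+w<a$ and $c>0$. Let $P(\xi)$ be the heptagon with corners
$$(t,0),\ (a,0),\ (a,b+c),\ (a-w,b+c),\ (a-w,b),\ (0,b),\ (0,t).$$
It is an L-shaped table with one corner cut off at $45^\circ$, so $N=4$.

\begin{theorem}\label{hept}
There is a segment in $\cone$, no two points of which are proportional, such that the direction of $(1,2)$ is non-exceptional in $P(\xi)$ for all its points $\xi$. Any two of these heptagons are code equivalent with non-exceptional leaders. They are not similar, and they are not order equivalent with any non-exceptional leaders.
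\end{theorem}

We shall alternate large twists along disjoint curves, in the spirit of the non-uniquely ergodic examples of Keane \cite{Ke} and Gabai \cite{Ga}. The difficulty is to find enough twists which keep the surface the unfolding of a polygon.

The {\em opening} $[a-w,a]\times\{b\}$ divides $P(\xi)$ into two convex cells, the {\em room} below it and the {\em tower} above it. The directions which occur are the steep ones $(\pm1,\pm2)$ and the shallow ones $(\pm2,\pm1)$. Eight copies of each cell form the invariant surface, which is foliated by the trajectories. In the rest of this section, edges and vertices are those of these cells; in particular $(a,b)$ is a vertex. We measure transverse length by the determinant with the above vectors, and we call the transverse length of an edge its {\em width}. Widths are linear in $\xi$. They determine the foliation, because in each cell the leaves map the incoming edges to the outgoing edges preserving order and width. A {\em connection} is a leaf segment from a vertex to a vertex, and its {\em size} is the number of edges it crosses.

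Let $\gamma_1,\dots,\gamma_m$ be disjoint simple closed curves on the surface of $\xi$ which avoid the vertices, are transverse to the leaves, and cross all edges in the sense of the flow. Cut along each $\gamma_i$ and insert an annulus in which every leaf makes $n_i\ge1$ full turns parallel to $\gamma_i$, and then goes on as before. At each crossing with $\gamma_i$, the width of an edge grows by $n_i$ times the transverse length of $\gamma_i$. If the new widths are those of $\xi'\in\cone$, then the new foliation is that of $\xi'$, and we call $\xi'$ a {\em twist} of $\xi$. The construction shows the following.
\begin{itemize}
\item[($*$)] The leaf leaving a given vertex in a given direction is a connection for $\xi'$ if and only if it is one for $\xi$. Its size for $\xi'$ is at least its size for $\xi$, and is larger if the connection of $\xi$ crosses some $\gamma_i$.
\end{itemize}

Define vectors $\eta_j$ in the closure of $\cone$, and linear forms $k_j$, by
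$$
\begin{array}{llll}
\eta_1=(1,0,0,0,0),&k_1=4b,\qquad&\eta_4=(0,0,0,0,1),&k_4=4w,\\
\eta_2=(0,1,0,0,0),&k_2=4a,&\eta_5=(5,3,0,0,0),&k_5=4(3a-5b),\\
\eta_3=(1,0,0,1,0),&k_3=4(b+c),\qquad&\eta_6=(5,3,2,0,0),&k_6=6(a-b-t).
\end{array}
$$
Put $M_j\xi=\xi+k_j(\xi)\eta_j$. Since $k_j(\eta_j)=0$, the map $M_j$ is invertible and $M_j^n\xi=\xi+nk_j(\xi)\eta_j$.

\begin{lemma}\label{moves}
Let $\xi\in\cone$ and $n\ge1$. Then $M_j^n\xi$ is a twist of $\xi$ in each of the following cases:
\begin{itemize}
\item[(i)] $j\le4$;
\item[(ii)] $j=5$, and $b/a$, $t/a$, $w/a$ are small enough;
\item[(iii)] $j=6$, and $|b/a-3/5|$, $t/a$, $w/a$ are small enough.
\end{itemize}
The thresholds do not depend on $n$ or $c$.
\end{lemma}

\begin{proof}
(i) The maps $M_1,\dots,M_4$ widen the respective {\em slabs}
$$t<x<a-w,\qquad t<y<b,\qquad a-w<x<a,\qquad b<y<b+c .$$
Cut $P(\xi)$ inside the slab along any segment parallel to its boundary lines. The cut has length $H=k_j(\xi)/4$. It lifts to four disjoint closed transversals, two of transverse length $2H$ and two of transverse length $4H$. Widening the slab by $4nH$ adds $8nH$, respectively $4nH$, to the widths of the edges they cross. This corresponds to $4n$, respectively $n$, turns.

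For the other cases, unfold the room in its horizontal and vertical sides. The steep copies form a torus $\mathbb T_1=\R^2/(2a\Z\times2b\Z)$ with flow direction $(1,2)$. The shallow copies form a second such torus $\mathbb T_2$ with flow direction $(2,1)$. From each torus the diamond $|x|+|y|<t$ is removed, and the opening becomes the slit $[a-w,a+w]\times\{b\}$. We name the sides of the diamond NE, NW, SW, SE. A leaf arriving at a point $z$ of SW continues from $-z$ in the other torus. A leaf arriving at SE in $\mathbb T_1$, or at NW in $\mathbb T_2$, continues from the same point of the other torus. Up to constants, these gluings match the transverse coordinates $2x-y$ on $\mathbb T_1$ and $2y-x$ on $\mathbb T_2$. Our curves will avoid the slits.

(ii) For the plain $5\times3$ rectangle, the leaves through the corners divide each torus into two cylinders of width $1$. Their core curves have classes $(3,10)$ in $\mathbb T_1$ and $(6,5)$ in $\mathbb T_2$. The number of their crossings with any edge equals its width for $\eta_5$. They avoid the squares of some fixed half-side $\eps$ centred at the corners.

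Transport these curves to the tori of $\xi$ by scaling $x$ linearly and by mapping the $y$-intervals $[0,\eps]$ and $[\eps,3]$ linearly onto $[0,t]$ and $[t,b]$, extended by reflections. Under (ii) the images avoid the diamonds and the slits and have slopes in $(0,1/2)$. So they are closed transversals, each of transverse length $12a-20b=k_5(\xi)$. Use $n$ turns for each.

(iii) Consider two closed paths $\beta$ and $\alpha$, each made of one arc in each torus. The arcs start on the diamond at the origin and follow a lattice vector to another lift of the diamond, as in the table. The last column is the change in the transverse coordinate between the midpoints of the two sides.
$$
\begin{array}{c|c|c|c|c|c}
&\text{torus}&\text{from}&\text{vector}&\text{to}&\text{change}\\ \hline
\beta&\mathbb T_1&\text{NE}&(2a,6b)&\text{SW}&4a-6b-t\\
\beta&\mathbb T_2&\text{NE}&(2a,2b)&\text{SW}&4b-2a-t\\
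\alpha&\mathbb T_1&\text{NW}&(0,2b)&\text{SE}&3t-2b\\
\alpha&\mathbb T_2&\text{SE}&(6a,4b)&\text{NW}&8b-6a+3t
\end{array}
$$
At $(a,b,t)=(5,3,0)$ the four changes are $2,2,-6,-6$. So under (iii) the transverse coordinate is monotone along each of the two paths.

The midpoint of each lattice vector is a copy of a corner of the rectangle, and the vector meets no other such copy in its interior. Replace each arc by two non-crossing broken lines, which pass on either side of this midpoint at a distance small compared with $a$ but large compared with $t$ and $w$. Let them start and end at the quarter points of the sides of the diamond. In each torus the two lattice vectors form a basis, so they meet only at the origin. Their cyclic order there agrees with that of the sides from which they leave and at which they arrive. We thus obtain four disjoint closed transversals, which cross the edges in the sense of the flow. The two copies of $\beta$ have transverse length $2(a-b-t)$, and the two copies of $\alpha$ have transverse length $6(a-b-t)$.

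Following the four vectors through the grid gives the number of crossings with each edge, counted for both copies together:
$$
\begin{array}{c|cccc|cccc|cc}
&\multicolumn{4}{c|}{\mathbb T_1}&\multicolumn{4}{c|}{\mathbb T_2}&\text{NE}&\text{NW}\\
&\text{bottom}&\text{top}&\text{left}&\text{right}&\text{bottom}&\text{top}&\text{left}&\text{right}&\text{SW}&\text{SE}\\ \hline
\beta&2&3&0&1&0&1&0&1&2&0\\
\alpha&0&1&1&0&3&2&2&3&0&2\\ \hline
3\beta+\alpha&6&10&1&3&3&5&2&6&6&2
\end{array}
$$
For $\eta_6$ the bottom, top, left and right sides have lengths $3,5,1,3$, and the sides of the diamond have widths $3t=6$ and $t=2$. So the last row lists exactly the widths for $\eta_6$. With $9n$ turns along the copies of $\beta$ and $n$ turns along those of $\alpha$, the widths grow by those of $nk_6(\xi)\eta_6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hept}]
{\em Construction of the segment.} Repeat periodically the following cycle of pairs:
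\begin{multline*}
(\eta_1,\eta_4)\xrightarrow{M_1}(\eta_2,\eta_4)\xrightarrow{M_2}(\eta_6,\eta_4)\xrightarrow{M_6}(\eta_5,\eta_4)\\
\xrightarrow{M_5}(\eta_1,\eta_4)\xrightarrow{M_4}(\eta_1,\eta_3)\xrightarrow{M_3}(\eta_1,\eta_4).
\end{multline*}
A step labelled $M_j$ replaces $\eta_j$ by a vector $\eta'$ and keeps the other vector $\eta''$. In each case $k_j(\eta')>0$ and $k_j(\eta'')=0$. Moreover, the hypothesis of Lemma \ref{moves} for $M_j$ holds at all points of $\cone$ near any positive combination of $\eta'$ and $\eta''$. For $s,s'>0$ we have
\begin{equation}\label{approx}
M_j^n\Big(\frac{s\,\eta'}{n\,k_j(\eta')}+s'\eta''\Big)\longrightarrow s\,\eta_j+s'\eta''\qquad(n\to\infty).
\end{equation}

Start with two non-proportional positive combinations $y_0,y_0'$ of $\eta_1,\eta_4$, and a compact convex neighbourhood $U_0\subset\R^5$ of $[y_0,y_0']$. Suppose that $y_{i-1},y'_{i-1},U_{i-1}$ have been chosen, and let $M_j$ label the $i$-th step. By (\ref{approx}) there are a power $A_i=M_j^{n_i}$ and positive combinations $y_i,y_i'$ of the next pair such that $A_iy_i$ and $A_iy_i'$ are as close as we wish to $y_{i-1}$ and $y'_{i-1}$. Then choose a compact convex neighbourhood $U_i$ of $[y_i,y_i']$ so small that $A_iU_i\subset U_{i-1}$, that $k_j>0$ on $U_i$, and that Lemma \ref{moves} applies on $U_i\cap\cone$. With good enough approximations, $A_1\cdots A_iy_i$ and $A_1\cdots A_iy_i'$ converge to non-proportional vectors $\xi$ and $\xi'$.

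Let $\zeta\in[\xi,\xi']$ and $\zeta_i=(A_1\cdots A_i)^{-1}\zeta$. By compactness and convexity, $\zeta_i\in U_i\cap\overline\cone$. The difference $\zeta_i-\zeta_{i+6}$ is a combination of all six $\eta_j$ with positive coefficients, and such a combination lies in $\cone$. Hence $\zeta_i\in\cone$, and $\zeta_{i-1}$ is a twist of $\zeta_i$ for every $i\ge1$.

{\em There are no connections.} Suppose that $\zeta$ has a connection. By ($*$), every $\zeta_i$ has one with the same initial vertex and direction, and the sizes do not increase with $i$. Before crossing any edge, this connection enters one of the four open slabs, which can be specified from the vertex and direction alone. This is immediate except for the leaf leaving $(t,0)$ in direction $(-1,2)$ and the leaf leaving $(0,t)$ in direction $(2,-1)$. These enter the second and the first slab, respectively. Whenever $A_i$ widens that slab, we can place the cut in Lemma \ref{moves}(i) so that the connection of $\zeta_i$ crosses it. So the size drops infinitely often, which is absurd. Thus the direction of $(1,2)$ is non-exceptional in $P(\zeta)$.

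{\em The codes agree.} For fixed $n$, consider the points of the edges which reach a vertex within $n$ steps. They move continuously with $\zeta\in[\xi,\xi']$. Since there are no connections, they never collide with each other or with a vertex. So all the $P(\zeta)$ have the same finite words in this direction. An infinite code in one of these polygons therefore defines a nested sequence of closed intervals in any other. A point of their intersection has the same code, unless it is eventually an endpoint of the intervals. That happens for only countably many codes, whereas there are uncountably many. This yields leaders with equal codes, and their foot points are dense by minimality.

Finally, the cyclic sequence of angles of $P(\zeta)$ has no symmetry. So two of these heptagons are similar only if their parameters are proportional. The last assertion now follows from Theorem \ref{order}.
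\end{proof}

\end{document}
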